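\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathfrak p}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\title{On the exceptional reductions of $K3$ surfaces over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Charles determined the smallest Picard number among the reductions of a $K3$ surface over a number field. We make his theorem effective and uniform in the surface: the minimum is attained at a place whose norm is bounded by a power of the product of the bad primes. When the minimum is the Picard number of the surface itself, we also bound from below the number of places where it is exceeded. This bound needs no assumption on the reduction type, and its exponent grows with the endomorphism field of the transcendental Hodge structure.
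\end{abstract}

\maketitle

\section{Introduction}

We study two quantitative questions about the Picard numbers of the reductions of a $K3$ surface. Let $X$ be a $K3$ surface over a number field $k\subset\C$. Write $\rho$ for its geometric Picard number, and $\rho_\p$ for that of its reduction at a good place $\p$. Let $T$ be the transcendental part of $H^2(X_\C,\Q)$. Its algebra $E$ of Hodge endomorphisms is a totally real or a CM field \cite{Za83}. Let $F$ be the maximal totally real subfield of $E$, and put
$$d=[F:\Q],\qquad r=\dim_F T,\qquad \eta=\begin{cases}0&\text{if $r$ is even,}\\ d&\text{if $r$ is odd.}\end{cases}$$
The main theorem of Charles \cite[Theorem 1]{Ch14}, combined with the Tate conjecture, says that $\rho_\p\geq\rho+\eta$. Equality holds for infinitely many $\p$, and on a set of density $1$ once $k$ is large enough. The Tate conjecture for $K3$ surfaces is now a theorem; we only use it in characteristic at least $5$, see \cite{MP15}.

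Call $\p$ \emph{exceptional} if $\rho_\p>\rho+\eta$, and let $J(B)$ be the number of exceptional places of norm at most $B$.

\begin{question}\label{q1}
How large is the first good place that is not exceptional?
\end{question}

\begin{question}\label{q2}
How fast does $J(B)$ grow?
\end{question}

The first question matters for computing Picard numbers by reduction, as in van Luijk's method \cite{vL07}. The proof in \cite{Ch14} gives no bound. The closest result we know concerns abelian varieties. Under the generalized Riemann hypothesis (GRH), Zywina \cite{Zy19} bounds the first place with a Frobenius torus of maximal rank in terms of the Faltings height and the bad primes.

Concerning the second question, Costa, Elsenhans and Jahnel \cite{CEJ20} showed that exceptional places can have positive density over $k$ itself, and Huang \cite{Hu26} computed the densities in general. When the density is zero, the heuristics of Costa and Tschinkel \cite{CT14} suggest the order of magnitude $\sqrt B/\log B$ in typical cases. For even $r$ it is known that $J(B)$ tends to infinity. This is due to Charles \cite{Ch18} and Shankar--Tang \cite{ST20} for certain Kummer surfaces, to Shankar, Shankar, Tang and Tayou \cite{SSTT22} when $X$ has potentially good reduction everywhere, and to Tayou \cite{Ta22} in general. The preprint \cite{LB26} gives a quantitative lower bound for the Kummer surface of a product of two elliptic curves.

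\bigskip

Our first result is an effective form of Charles' theorem. It involves neither the height nor the degree of $X$, nor the size of the image of Galois.

\begin{thm}\label{effective}
There are effective constants $c,\alpha>0$, depending only on $[k:\Q]$, with the following properties. Let $\Delta$ be a squarefree integer divisible by $6$, by the primes ramified in $k$, and by those below a place of bad reduction of $X$.
\begin{enumerate}
\item There is a place $\p\nmid\Delta$ of norm at most $\Delta^c$ such that $\rho_\p=\rho+\eta$. Under GRH, there is one of norm at most $c(\log\Delta)^2$.
\item Assume that Galois acts trivially on $H^2(X_{\overline k},\mu_3)$. Then, for all $B\geq2$,
$$J(B)\leq c\,\frac{B}{\log B}\Big(\frac{\log\Delta}{\log B}\Big)^{\alpha}.$$
Under GRH, $J(B)\leq c\,B^{1-\alpha}\log\Delta$.
\end{enumerate}
\end{thm}

\begin{rk}
The assumption in (2) holds after an extension of absolutely bounded degree, with the same $\Delta$. Under GRH, part (1) finds a prime of smallest Picard number for a smooth quartic over $\Q$ in polynomial time. It suffices to count points over extensions of degree at most $22$ of the prime fields within the stated bound.
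\end{rk}

The second result goes in the opposite direction, and its proof takes up most of the paper.

\begin{thm}\label{lower}
Let $X$ be a $K3$ surface over a number field for which $r$ is even and at least $4$. Then, as $B$ tends to infinity,
$$J(B)\gg_X\Big(\frac{\log B}{\log\log B}\Big)^{\frac{2}{r-2}}.$$
\end{thm}

\begin{rk}\label{cm}
Nothing is assumed about the bad reduction of $X$. As $r=(22-\rho)/d$, real or complex multiplication improves the exponent whenever $d>1$. For instance the exponent is $1$ if $\rho=2$ and $d=5$. In the remaining even case $r=2$, the surface is of CM type, and $J(B)$ grows at least like a power of $B$ by \cite[Theorem 1.1]{It20}.
\end{rk}

An abelian surface over $\overline{\mathbb F}_p$ of Picard number greater than $2$ is isogenous to the square of an elliptic curve. Passing to Kummer surfaces, we obtain a quantitative form of the main result of \cite{ST20}.

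\begin{cor}
Let $A$ be an abelian surface over a number field whose geometric endomorphism algebra is a real quadratic field. There are $\gg\log B/\log\log B$ places of norm at most $B$ where the reduction of $A$ is geometrically isogenous to the square of an elliptic curve.
\end{cor}

\begin{rk}
Theorem \ref{lower} is far from the expected order of magnitude. It has content only when the primes below exceptional places have density zero. We prove no lower bound for odd $r$. That case contains the problem of finding infinitely many supersingular places for an elliptic curve over an arbitrary number field.
\end{rk}

\bigskip

The proof of Theorem \ref{lower} does not use the Borcherds products, Green functions and toroidal compactifications of \cite{SSTT22} and \cite{Ta22}. We join $X$ to a CM surface $X_0$ by a curve in moduli. The height of a Noether--Lefschetz point of the curve can be measured by its proximity to either surface. At $X_0$, supersingular reduction gives the order of magnitude of these heights, a crude counterpart of the formulas of \cite{GZ85} and \cite{BKY12}. At $X$, the same heights have to be accounted for by exceptional places.

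Comparing a global height with local terms, and estimating the latter through lattices of classes that deform, is the strategy of \cite{Ch18}, \cite{ST20} and \cite{SSTT22}. The use of the global bound to control short vectors also comes from \cite{SSTT22}. Lattices at places of bad reduction appear in \cite{Ta22}; we construct them differently, by an argument in characteristic zero.

\bigskip

Theorem \ref{effective} is proved in section 2. Section 3 constructs the curve and section 4 the local lattices. Section 5 treats the CM surface, and section 6 completes the proof of Theorem \ref{lower}.

\section{Places of smallest Picard number}

Here we prove Theorem \ref{effective}. Serre's bounds in \cite{Se81} depend on the $\ell$-adic group under consideration. The following lemma removes this dependence. Its first step is the device used by Faltings \cite{Fa83} to distinguish Galois representations by finitely many traces.

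\begin{lem}\label{zeros}
There are absolute constants $c_1,\alpha_1>0$ with the following property. Let $\G$ be a closed subgroup of $1+3M_{22}(\Z_3)$. Let $f$ be a polynomial over $\Q_3$ of degree at most $22$ in the matrix entries, not identically zero on $\G$. For each $j\geq1$, there is an open normal subgroup $\G_j$ of index at most $3^{c_1j}$ such that the zeros of $f$ map to a proper subset of $\G/\G_j$, of relative size at most $c_13^{-\alpha_1j}$.
\end{lem}

\begin{proof}
Let $m$ be the dimension of the space of polynomials of degree at most $22$, and let $V$ be the space of their restrictions to $\G$. The $\Z_3$-valued functions form a translation-invariant lattice $V^\circ$ in $V$. Let $\G_j$ be the kernel of the action on $V^\circ/3^jV^\circ$. Its index is at most $3^{m^2j}$.

Scale $f$ so that $\max_\G|f|=|f(g_0)|=1$ for some $g_0$. A coset of $\G_j$ containing a zero of $f$ lies in the set $\{|f|\leq3^{-j}\}$, which does not contain $g_0$. We have to bound the Haar measure of this set.

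Let $g\in\G$. Since $g\equiv1$ modulo $3$, left translation by $g$ on $V$ has the form $1+3A$, where the characteristic polynomial of $A$ is integral. For $t\in\Z_3$,
$$f(g^tg_0)=\sum_{i\geq0}\frac{3^ia_i}{i!}\,t(t-1)\cdots(t-i+1),\qquad a_i=(A^if)(g_0).$$
By Cayley--Hamilton, $|a_i|$ attains its maximum for some $i<m$. Also $3^{-i}\leq|3^i/i!|\leq3^{-i/2}$. This power series in $t$ therefore has Weierstrass degree at most $2m$, and its Gauss norm is at least $|f(g_0)|=1$. By Weierstrass preparation, the $t\in\Z_3$ with $|f(g^tg_0)|\leq3^{-j}$ form a set of measure at most $2m\,3^{-j/2m}$.

For $t\in\Z_3^*$, the map $g\mapsto g^t$ permutes every finite quotient of the pro-$3$ group $\G$, so it preserves Haar measure. Averaging over $g$ and over $t\in\Z_3^*$ shows that $\{|f|\leq3^{-j}\}$ has measure at most $3m\,3^{-j/2m}$.
\end{proof}

We need the following forms of Chebotarev's theorem. Let $K'/K$ be a Galois extension of number fields, where $K'\ne\Q$ has degree $m$ and absolute discriminant $D$. Fix a nonempty union of conjugacy classes, of relative size $\beta$, and let $\pi(B)$ count the unramified places of norm at most $B$ with Frobenius in it.
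\begin{itemize}
\item The first such place has norm at most $D^{O(1)}$ \cite[Theorem 1.1]{LMO79}, and $O((\log D)^2)$ under GRH \cite[Th\'eor\`eme 5]{Se81}.
\item If $\log B$ exceeds a suitable absolute multiple of $\log(Dm^m)$, then $\pi(B)\ll\beta B/\log B$ \cite[Theorem 1.1]{TZ19}.
\item Under GRH, $\pi(B)\ll\beta\,(B+B^{1/2}\log(DB^m))$ \cite[Th\'eor\`eme 4]{Se81}.
\end{itemize}
If $K'/\Q$ is unramified outside $\Delta$, then $\log D\ll m\log(m\Delta)$ with a constant depending only on $[K:\Q]$, see \cite[\S1]{Se81}.

\begin{proof}[Proof of Theorem \ref{effective}]
Let $k'/k$ be the extension cut out by $H^2(X_{\overline k},\mu_3)$, and let $\G$ be the image of the absolute Galois group of $k'$ acting on $H^2(X_{\overline k},\Z_3(1))$. The only root of unity that can be an eigenvalue of an element of $\G$ is $1$. By the Tate conjecture, for a place $\p\nmid\Delta$ of $k'$, the multiplicity of $1$ as an eigenvalue of Frobenius is $\rho_\p$.

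Let $f(g)$ be the coefficient of $t^{\rho+\eta}$ in $\det(t+1-g)$. Since $\rho_\p\geq\rho+\eta$, the place $\p$ is exceptional exactly when $f$ vanishes on its Frobenius. By Charles' theorem over $k'$, the class function $f$ is not identically zero on $\G$. Let $k_j/k'$ be the extension with group $\G/\G_j$ given by Lemma \ref{zeros}. It is unramified over $\Q$ outside $\Delta$.

Let $K'$ be the Galois closure of $k_1(\sqrt\Delta)$ over $\Q$. Its degree is bounded in terms of $[k:\Q]$, and it is ramified exactly at the primes dividing $\Delta$. Choose $\sigma\in\mathrm{Gal}(K'/k')$ whose image in $\G/\G_1$ is not that of a zero of $f$. The first unramified prime $p$ with Frobenius conjugate to $\sigma$ satisfies the bounds in (1). Some place of $k'$ of norm $p$ has Frobenius $\sigma$, so it is not exceptional. Neither is the place of $k$ below it. This proves (1).

In (2) we have $k'=k$. For the field $k_j$, the quantity $\log(Dm^m)$ is $O(3^{2c_1j}\log\Delta)$. Take $j$ as large as possible such that $3^{2c_1j}\log\Delta$ is at most a suitable small multiple of $\log B$. Then $J(B)\ll3^{-\alpha_1j}B/\log B+\log\Delta$, which gives the first bound. If there is no such $j\geq1$, that bound is trivial. Under GRH, take $3^{2c_1j}$ of the order of $B^{1/3}$.
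\end{proof}

\section{Noether--Lefschetz points on a curve}

For the rest of the paper, $r$ is even and at least $4$. Implied constants may depend on $X$ and on the auxiliary choices below.

\subsection{An auxiliary family}

Put $N=NS(X_\C)$ and $n=dr$. Let $T_\Z$ be the transcendental lattice, and let $\mathcal O$ be the order of $F$ preserving it. We write $(u,v)$ for the \emph{negative} of the intersection pairing, put $Q(v)=(v,v)$, and omit Tate twists. There is a unique $F$-bilinear form $\langle u,v\rangle$ on $T$ with trace $(u,v)$. Put $q(v)=\langle v,v\rangle$.

Let $\sigma_0$ be the embedding through which $F$ acts on $H^{2,0}$, and put $T_0=T\otimes_{F,\sigma_0}\C$. The form $q$ has signature $(r-2,2)$ at $\sigma_0$ and is positive definite at the other real places. Let $\mathcal D$ be the component containing the period of $X$ of the space of isotropic lines $\C\omega\subset T_0$ with $(\omega,\overline\omega)<0$. It has dimension $r-2$.

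\begin{lem}\label{cmpoint}
There is a point of $\mathcal D$ at which $T$ has no nonzero Hodge class and its Hodge endomorphisms form a CM field $E_0$ of degree $n$.
\end{lem}

\begin{proof}
The characteristic polynomial of the generic element of $\mathfrak{so}(T,q)$ is irreducible, since the Weyl group of type $D_{r/2}$ permutes its roots transitively. At $\sigma_0$, consider the elements that have distinct nonzero purely imaginary eigenvalues and preserve a negative definite plane. They form a nonempty open set. Hilbert sets are dense in the real topology, so this set contains some $\gamma\in\mathfrak{so}(T,q)$ whose characteristic polynomial is irreducible over $F$.

The eigenvalues of $\gamma$ are purely imaginary at the other real places too, as $q$ is definite there. Hence $E_0=F[\gamma]$ is a CM field of degree $n$. One of the two eigenlines in the negative plane lies in $\mathcal D$. At this point $E_0$ acts by Hodge endomorphisms. The Hodge classes form a proper $E_0$-subspace of $T$, hence vanish. The endomorphism algebra is then a field of degree at most $n$, so it is $E_0$.
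\end{proof}

\begin{prop}\label{family}
There exist a finite extension $K$ of $k$, a smooth geometrically connected curve $C$ over $K$ with smooth completion $\overline C$, a smooth projective family of $K3$ surfaces $\X\to C$, and points $y_0,y_1\in C(K)$ such that:
\begin{enumerate}
\item $\X_{y_1}=X_K$, and the period of $X_0=\X_{y_0}$ is as in Lemma \ref{cmpoint};
\item the monodromy group is an arithmetic subgroup $\Gamma$ of $SO(T,q)$, acting trivially on $N$ and on $T_\Z/3T_\Z$, and the period map takes values in $Y=\Gamma\backslash\mathcal D$;
\item the period map extends to $\overline C\to Y$, except possibly if $F=\Q$ and $T$ is a sum of two hyperbolic planes.
\end{enumerate}
\end{prop}

\begin{proof}
Polarize $X$. Over $\overline\Q$, a component of the fine moduli space of polarized $K3$ surfaces with level structure is an open subvariety of an orthogonal Shimura variety, see \cite{Ri10}, \cite{MP15}. For a small enough congruence subgroup $\Gamma$, the connected Shimura variety $Y$ maps to the latter by a finite morphism defined over $\overline\Q$. We get a family over an open subset $Y^\circ$ of $Y$. This subset contains all points where $T$ has no Hodge class, and in particular $\overline\Q$-points corresponding to $X$ and to the CM point.

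Blow up these two points in the Baily--Borel compactification of $Y$, and take a general one-dimensional linear section over $\overline\Q$ in a projective embedding. Let $C$ be its part above $Y^\circ$. It is smooth and meets both exceptional divisors. By \cite[Theorem 1.1]{FL81}, it is irreducible and $\pi_1(C_\C)$ surjects onto $\pi_1(Y^\circ_\C)$, hence onto $\Gamma$.

If $F\neq\Q$, then $q$ is anisotropic and $Y$ is projective. If $F=\Q$, the boundary has dimension at most $1$, with equality only if $T$ contains an isotropic plane. Outside the case excluded in (3) it has codimension at least $2$, so the linear section avoids it.
\end{proof}

By Borel's density theorem, every subgroup of finite index of $\Gamma$ acts irreducibly on $T_0$. This has two consequences.
\begin{itemize}
\item[(M1)] No nonzero vector of $T\otimes\Q_3$ has a finite orbit under monodromy.
\item[(M2)] If $\omega$ is a local generator of $H^{2,0}$ on $C$, its values in a flat frame span $T_0$. For a flat section $v$ of $T\otimes\C$, the function $(v,\omega)$ thus vanishes identically only if the component of $v$ in $T_0$ is zero.
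\end{itemize}

The field $F$ commutes with $\Gamma$. It acts on the part of the algebraic de Rham bundle orthogonal to $N$, by regularity of the connection \cite{De70}. Hodge endomorphisms of $K3$ surfaces are absolute Hodge \cite{DMOS82}. Applying this at $y_1$ and enlarging $K$, we may assume that $F$ acts on the corresponding $3$-adic sheaf on $C$ over $K$, and that the classes in $N$ come from line bundles on $\X$.

\subsection{Degrees and heights}

A \emph{special pair} $(z,v)$ consists of a geometric point $z$ of $C$ and a nonzero class $v\in NS(\X_z)$ orthogonal to $N$. Then $q(v)\in F$ is totally positive, and $z\neq y_0,y_1$. Let $e(z,v)$ be the length of the local ring of $\mathrm{Pic}_{\X/C}$ at $(z,v)$. The exponential sequence on the infinitesimal neighborhoods of $\X_z$ gives
\begin{equation}\label{mult}
e(z,v)=\mathrm{ord}_z(v,\omega),
\end{equation}
where $v$ is extended horizontally. This is finite by (M2), so special pairs are defined over $\overline K$. For $\mu\in F$ and $R\geq 2$, put
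$$Z(\mu)=\sum_{q(v)=\mu}e(z,v)\,[z],\qquad Z[R]=\sum_{\Tr\mu\leq R^2}Z(\mu).$$
These sums are Galois-invariant, since $q(v)$ can be computed $3$-adically.

\begin{lem}\label{degree}
We have $\deg Z[R]\ll R^n$.
\end{lem}

\begin{proof}
Suppose that the period map extends to $\overline C$. Cover $\overline C(\C)$ by finitely many closed discs, near each of which it lifts to $\mathcal D$. On such a disc all Hodge norms are comparable, and $Q(v)$ is the square of the Hodge norm of $v$ at any point where $v$ is a Hodge class. So only $O(R^n)$ vectors $v$ contribute. The functions $(v,\omega)$ are nonzero and lie in a finite-dimensional space of holomorphic functions. By compactness of its unit sphere, they have a bounded number of zeros in the disc.

In the remaining case, identify $(T,Q)$ with $(M_2(\Q),\det)$ and $\mathcal D$ with a product of two upper half-planes, so that $(v,\omega)$ is a unit times $\tau-v\tau'$ for $\det v>0$. After passing to a finite \'etale cover of $C$, the invariants $j(\tau)$ and $j(\tau')$ are regular functions. Choose an integer $c>0$ with $cT_\Z\subset M_2(\Z)$. Let $\Phi_m$ be the modular polynomial attached to all integral matrices of determinant $m$. It has degree $\sum_{a\mid m}a$ in each variable, and $\Phi_m(j(\tau),j(\tau'))$ is nonzero above $y_1$. Stabilizers in $SL_2(\Z)$ have order at most $6$. So the pairs with $\det(cv)=m$ have total multiplicity $O(\sum_{a\mid m}a)$. The sum over $m\leq c^2R^2$ is $O(R^4)$.
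\end{proof}

Let $y$ be $y_0$ or $y_1$, and let $t\in K(C)$ be a local parameter at $y$. Fix a finite set $S$ of places of $K$. It contains the archimedean places and those above primes that divide $6\det N$ or ramify in $K$. We take it so large that, outside $S$, the curve $\overline C$ has a smooth proper model with \'etale boundary, the family extends to a smooth projective one over the complement $\mathcal C$ of the boundary, and each $y$ extends to a section of $\mathcal C$ with local parameter $t$.

For a place $w$, let $\C_w$ be the completed algebraic closure of $K_w$, with the absolute value extending the usual one on $\Q$, and let $n_w$ be the local degree. Let $D_w\subset C(\C_w)$ be a neighborhood of $y$ that $t$ identifies with a disc $\{|t|<\varrho_w\}$. For $w\notin S$ we take the residue disc, with $\varrho_w=1$. For $w\in S$ the radius will be chosen small. Put $\lambda_w=\log(\varrho_w/|t|)$ on $D_w$ and $\lambda_w=0$ elsewhere, and extend $\lambda_w$ additively to divisors.

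The $\lambda_w$ are local Weil heights for the divisor $y$ on $\overline C$. For an effective divisor $Z$ over $K$ avoiding $y_0$ and $y_1$, put $h_y(Z)=\sum_wn_w\lambda_w(Z)$. The divisors $2y_0-y_1$ and $2y_1-y_0$ are ample, so their heights are bounded below. Hence
\begin{equation}\label{compare}
h_{y_1}(Z)\leq2h_{y_0}(Z)+O(\deg Z),\qquad h_{y_0}(Z)\leq2h_{y_1}(Z)+O(\deg Z).
\end{equation}

\section{Local lattices}

Fix $y\in\{y_0,y_1\}$. We attach to each place $w$ a Euclidean lattice $L_w$ of rank at most $n$, and a \emph{depth} function $\delta_w$ on its nonzero vectors. Together they control $\lambda_w(Z(\mu))$. If $w$ is finite, $p$ denotes its residue characteristic and $\|v\|^2=Q(v)$.

\subsection{Places outside $S$}

Let $L_w$ be the orthogonal of $N$ in the geometric N\'eron--Severi group of the reduction of $\X_y$ at $w$. It is positive definite by the Hodge index theorem. Put $W=W(\overline{\mathbb F}_p)$. Let $L_{w,j}$ be the subgroup of classes that lift to $\X_y\otimes W/p^j$, and put $\delta_w(v)=j\log p$ for the largest $j$ with $v\in L_{w,j}$. Thus $\delta_w(v)\geq\log p$.

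\begin{prop}\label{good}
Let $w\notin S$.
\begin{enumerate}
\item The lattice $L_w$ is stable under $\mathcal O$, the form $q$ is $F$-valued on it, and
$$\lambda_w(Z(\mu))=\sum_{0\neq v\in L_w,\ q(v)=\mu}\delta_w(v).$$
\item If $L_{w,j}$ has rank $n$, its covolume is at least $p^j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $0\neq v\in L_w$. By \cite[Proposition 1.5]{De81}, the locus of $\mathrm{Spf}\,W[[t]]$ over which $v$ deforms is defined by one equation $f_v$. It is not a unit. Since $NS(\X_y)=N$, we have $f_v(0)\neq0$, and $\delta_w(v)=-\log|f_v(0)|$.

Suppose that $p$ divides $f_v$. By Grothendieck's existence theorem, $v$ then gives a divisor class over the geometric generic point of the reduction of $\mathcal C$. Such a class has a finite monodromy orbit. But a lisse sheaf on $\mathcal C$ is tame along the boundary, and has the same geometric monodromy on all fibers \cite[XIII]{SGA1}. This contradicts (M1).

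We may therefore take $f_v$ to be a distinguished polynomial of positive degree. Its roots are the special pairs $(z,v')$ with $z\in D_w$ that specialize to $v$, with multiplicities $e(z,v')$. So $\sum e(z,v')\lambda_w(z)=\delta_w(v)$. As there is at least one root, $q(v)=q(v')\in F$ and $\mathcal Ov\subset L_w$. Every special pair with $z\in D_w$ specializes to some nonzero $v$. This proves (1).

The crystalline Chern classes of $N\oplus L_{w,j}$ lie in $\mathrm{Fil}^1H^2_{dR}(\X_y\otimes W/p^j)$. The pairing there factors through $\mathrm{Fil}^1/\mathrm{Fil}^2$, which is free of rank $20$. If $N\oplus L_{w,j}$ has rank $22$, its Gram matrix is thus congruent modulo $p^j$ to a matrix over $W$ of corank at least $2$. Its determinant is divisible by $p^{2j}$, and (2) follows because $p\nmid\det N$.
\end{proof}

\subsection{Places in $S$}

Choose a field isomorphism $\C\simeq\C_w$ inducing $w$ on $K$, and use it to transport algebraic objects. Let $V$ be the orthogonal of $N$ in $H^2_{dR}(\X_y)\otimes\C_w$. For $\varrho_w$ small, horizontal sections converge on a neighborhood of the closed disc of radius $\varrho_w$. They identify the fibers over $D_w$ with $V$, compatibly with $F$. Choose a generator $\omega(t)$ of the Hodge line there, and put
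$$f_v(t)=(v,\omega(t)),\qquad\delta_w(v)=-\log|f_v(0)|\qquad(v\in V).$$
Both (M2) and \eqref{mult} are statements about formal horizontal sections, so they hold over $\C_w$.

If $w$ is archimedean, let $L_w\subset V$ be the transcendental lattice of $\X_y\otimes\C_w$, with its Hodge norm. Take $\varrho_w$ so small that the squares of the Hodge norms over $D_w$ agree within a factor $2$. Scale $\omega$ so that $|f_v|\leq\|v\|$ on the closed disc.

If $w$ is finite, let $L_w\subset V$ be the group generated by the classes $v$ of the special pairs $(z,v)$ with $z\in D_w$. These classes live on different surfaces, which may have bad reduction. To compare them we enlarge the lattice by a definite summand, a familiar device for orthogonal Shimura varieties. Here its purpose is to force Hodge loci to meet.

\begin{lem}\label{rigid}
Let $w\in S$ be finite. For $\varrho_w$ small enough, the following hold.
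\begin{enumerate}
\item $L_w$ is free of rank at most $n$, and $Q$ is rational and positive definite on it.
\item There is an integer $c>0$ such that $(z,cv)$ is a special pair whenever $0\neq v\in L_w$, $z\in D_w$ and $f_v(z)=0$.
\item If $g$ is a Hodge isometry of $T$ at $y$, then $(gv,v')\in\Q$ for all $v,v'\in L_w$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda=\Z^3$, with orthonormal basis $\beta_1,\beta_2,\beta_3$. Let $M$ be the quotient of the connected period domain of $T_\Z\oplus\Lambda$ by the congruence subgroup of level $3$. It is a smooth quasi-projective variety of dimension $n+1$. It carries an algebraic flat bundle $\mathcal V$ with regular singularities and an algebraic Hodge line. The period map $C_\C\to M$ is algebraic by Borel's theorem. The pull-back of $\mathcal V$ is the sum of our de Rham bundle and of the constant bundle defined by $\Lambda$, whose elements are Hodge classes along $C$.

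For $m\geq1$, the integral Hodge classes with $Q=m$ form an algebraic subvariety $M_m$ of $\mathcal V$, finite over $M$ \cite{CDK95}. It is smooth of pure dimension $n$, and the tautological section over it is horizontal. We transport all this to $\C_w$, and still call the points of the $M_m$, and zero, Hodge classes.

Let $o\in M(\C_w)$ be the image of $y$, so that $\mathcal V_o=V\oplus(\Lambda\otimes\C_w)$. Let $\omega_0\in V$ span the Hodge line, and choose an isotropic $\omega_1\in V$ with $(\omega_0,\omega_1)=1$. Near $o$, horizontal sections trivialize $\mathcal V$, and the Hodge line defines an \'etale map to the quadric of isotropic lines. So $o$ has an affinoid neighborhood $U$ on which the Hodge line is spanned by
$$\omega(\tau)=\omega_0+\tau-\tfrac12Q(\tau)\,\omega_1,$$
where $\tau$ runs through a closed polydisc in $\{\omega_0,\omega_1\}^\perp$. We identify $U$ with this polydisc. We take its radii to be equal, in coordinates where $Q=\tau_0^2+\tau_1\tau_2+\dots+\tau_{n-1}\tau_n$. For $\varrho_w$ small, $D_w$ maps to $U\cap V$.

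\medskip

Let $\Sigma\subset\mathcal V_o$ be the set of vectors that are Hodge classes at some point of $U$. The affinoid $M_m\times_MU$ has finitely many components, and the tautological section is a constant $v$ on each. So $\Sigma$ has finitely many elements of each norm.

The image of such a component is a closed analytic subset of dimension $n$ of the hypersurface $(v,\omega(\tau))=0$. This hypersurface is irreducible. Indeed, after rescaling, its equation reduces to a polynomial of degree at most $2$ whose quadratic part is a multiple of the irreducible form $\tau_0^2+\tau_1\tau_2+\cdots$. The component therefore maps onto the hypersurface. In other words,
\begin{equation}\label{star}
\text{$v\in\Sigma$ is a Hodge class at every $\tau\in U$ with $(v,\omega(\tau))=0$.}
\end{equation}
If two elements of $\Sigma$ have a common zero in $U$, it follows that their sum and difference lie in $\Sigma$ and that their pairing is an integer.

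\medskip

If $\tau\in U\cap V$ and $u\in U\cap(\Lambda\otimes\C_w)$ is isotropic, then $\omega(\tau+u)=\omega(\tau)+u$. Fix $\theta>0$ so small that the first two coordinates of such a $u$ can be any numbers of absolute value at most $\theta$. Call $v\in V$ \emph{small} if $|(v,\omega(\tau))|\leq\theta$ on $U$. Small vectors form a group, and $p^jv$ is small for any $v$ and large $j$. Put $\Lambda'=\Z\beta_1+\Z\beta_2$. Our choice of $\theta$ gives the following.
\begin{itemize}
\item[$(*)$] Let $v,v'$ be small, let $\beta,\beta'$ be a basis of $\Lambda'$, and let $\tau\in U\cap V$. Then $v+\beta$ and $v'+\beta'$ have a common zero of the form $\tau+u$, with $u$ as above.
\end{itemize}

Let $G$ be the set of small $v$ such that $v+\beta\in\Sigma$ for some primitive $\beta\in\Lambda'$. This then holds for all primitive $\beta$. Indeed, if $\beta,\beta'$ is a basis, $(*)$ applies to the elements $v+\beta$ and $\beta'-\beta$ of $\Sigma$ and gives $v+\beta'\in\Sigma$. Any two primitive vectors are joined by a chain of such steps. For $v,v'\in G$, apply $(*)$ to $v+\beta_1$ and $v'+\beta_2$. We find that $v-v'\in G$ and $(v,v')\in\Z$. So $G$ is a group with an integral form.

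For $v\in G$ and every integer $j$ we have $j^2Q(v)+1=Q(jv+\beta_1)>0$, so $Q(v)\geq0$. If $Q(v)=0$, all the elements $jv+\beta_1$ of $\Sigma$ have norm $1$, so $v=0$. Thus $G$ is positive definite. Elements of $G$ that are independent over $\Q$ have an invertible Gram matrix, so there are at most $n$ of them. Finally, $G$ lies in the dual of any finitely generated subgroup of full rank. Hence $G$ is a lattice.

Let $(z,v)$ be a special pair with $z\in D_w$, and let $\tau$ be the image of $z$. Then $p^jv\in G$ for large $j$. For $v'\in G$, $(*)$ gives a zero $\tau+u$ of $v'+\beta_1$. It is also a zero of $v$, so $(v,v')\in\Z$. Thus $L_w$ lies in the dual lattice $G^\vee$, which proves (1).

Put $c=[G^\vee:G]$. If $v\in L_w$ and $f_v(z)=0$, then $cv+\beta_1\in\Sigma$ is a Hodge class at $z$ by \eqref{star}. So is $cv$, and (2) follows from the Lefschetz theorem on $(1,1)$ classes.

\medskip

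For (3), extend $g$ by the identity on $\Lambda$. It defines a finite \'etale Hecke correspondence $\pi_1,\pi_2:M'\to M$, with a point $o'$ mapping to $o$ on both sides. It also defines a horizontal algebraic isomorphism $\pi_1^*\mathcal V\to\pi_2^*\mathcal V$, equal to $g$ at $o'$, a fixed integer multiple of which preserves Hodge classes. \'Etale maps are local isomorphisms. So there are a neighborhood $U'$ of $o$ and an integer $c'>0$ such that $c'g$ sends the Hodge classes at points of $U'$ into $\Sigma$.

Let $v,v'\in G$ and take $j$ large. Then $p^jv+\beta_1$ has a zero in $U'$, so $c'(p^jgv+\beta_1)\in\Sigma$ by \eqref{star}. By $(*)$ this vector has a common zero with $p^jv'+\beta_2$. Hence $c'p^{2j}(gv,v')\in\Z$.
\end{proof}

By (2), $\delta_w$ is finite on $L_w\setminus\{0\}$. For finite $w\in S$, we scale $\omega$ so that $|f_v|\leq1$ on the closed disc for all $v\in L_w$. Write $\delta_w^+=\max(\delta_w,0)$.

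\begin{prop}\label{bad}
Let $w\in S$.
\begin{enumerate}
\item If $(z,v)$ is a special pair with $z\in D_w$, then $v\in L_w$ and $\|v\|^2\leq2Q(v)$, and $q(v)$ depends only on $v\in L_w$. For fixed $v$, the sum $\sum_ze(z,v)\lambda_w(z)$ is at most $\delta_w(v)$ if $w$ is finite, and at most $\delta_w(v)+\log\|v\|$ otherwise.
\item For some constant $c$, we have $\sum_{0<\|v\|\leq R}\delta_w^+(v)\leq\lambda_w(Z[cR])+O(R^n\log R)$.
\item If $y=y_0$, then $\delta_w^+(v)\ll\log(2+\|v\|)$.
\end{enumerate}
\end{prop}

\begin{proof}
Jensen's formula reads
\begin{equation}\label{jensen}
\sum_{z\in D_w}\mathrm{ord}_z(f_v)\,\lambda_w(z)=\delta_w(v)+m_w(v).
\end{equation}
Here $m_w(v)$ is the logarithm of the Gauss norm of $f_v$ if $w$ is finite, and the mean of $\log|f_v|$ on the boundary circle otherwise. With \eqref{mult} and our normalizations, this gives (1).

Let $\mathbf F$ be $F$, or $E_0$ if $y=y_0$. Then $(av,v')\in\Q$ for $a\in\mathbf F$ and $v,v'\in L_w$. For archimedean $w$, this holds because $a$ is absolute Hodge. For finite $w$, the space $L_w\otimes\Q$ is stable under $F$ by construction, and for $E_0$ we use Lemma \ref{rigid}(3), since $E_0$ is spanned by its isometries.

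Let $(v_i)$ be a basis of $L_w$. Define additive maps $\xi_i:L_w\to\mathbf F$ by $\Tr(a\xi_i(v))=(av,v_i)$. If $v\neq0$, some $\xi_i(v)$ is nonzero. It has bounded denominator and conjugates $O(\|v\|)$. For an embedding $\sigma:\mathbf F\to\C_w$, let $v_\sigma$ be the component of $v$ in the $\sigma$-eigenspace of $V$. Then $\sigma(\xi_i(v))=(v_\sigma,v_i)$. For any fixed $w$-adic norm on $V$, the product formula therefore gives
\begin{equation}\label{liouville}
|v_\sigma|\gg\|v\|^{-n}.
\end{equation}

The eigenspaces of $E_0$ are lines, and $f_v(0)$ is a nonzero multiple of the coordinate of $v$ on one of them. This proves (3).

By (M2), $m_w(v)=\log|v_{\sigma_0}|+O(1)$. Indeed, on the $\sigma_0$-eigenspace $\exp m_w$ is a norm if $w$ is finite, and is continuous, homogeneous and positive otherwise. So $m_w(v)\geq-O(\log R)$ for $0<\|v\|\leq R$, by \eqref{liouville}. Each zero $z$ of $f_v$ gives a special pair: $(z,v)$ if $w$ is archimedean, and $(z,cv)$ by Lemma \ref{rigid} otherwise. Summing \eqref{jensen} over the $O(R^n)$ vectors $v$ proves (2).
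\end{proof}

\section{Heights with respect to the CM point}

Throughout this section, $y=y_0$. We use Minkowski's theorems and the transference inequalities between a lattice and its dual, see \cite{Ca59}. In particular, if the lattice points of a symmetric convex body span the ambient space, their number is $O(\mathrm{volume}/\mathrm{covolume})$, with a constant depending only on the dimension.

\begin{prop}\label{upper}
We have $h_{y_0}(Z[R])\ll R^n\log R$.
\end{prop}

\begin{proof}
By Buskin's theorem \cite{Bu19}, rational Hodge isometries of $K3$ surfaces are algebraic. So $E_0$ has a basis $a_1,\dots,a_n$ induced by integral cycles of codimension $2$ on $X_0\times X_0$. We may assume that $K$ and $S$ were chosen so that these cycles extend flatly outside $S$.

For $w\notin S$, each $a_i$ preserves $L_{w,j}$. Indeed, let $P$ be a component of one of the cycles and let $\mathcal L$ be a line bundle on $X_0\otimes W/p^j$. By Grothendieck--Riemann--Roch, the line bundle
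$$\det Rp_{2*}(\mathcal O_P\otimes p_1^*\mathcal L)\otimes(\det Rp_{2*}\mathcal O_P)^{-1}$$
has class $[P]_*c_1(\mathcal L)$ on the special fiber. The adjoint of $a_i$ is $\overline{a_i}$, so its operator norm is independent of $w$.

Suppose that $L_{w,j}$ contains a nonzero $v$ of length at most $R$. The $a_iv$ are then $n$ independent vectors of length $O(R)$. By Proposition \ref{good}(2), we have $p^j\ll R^n$, and $L_{w,j}$ has $O(R^n/p^j)$ vectors of length at most $R$. The places outside $S$ therefore contribute
$$\ll R^n\sum_{p^j\ll R^n}\frac{\log p}{p^j}\ll R^n\log R.$$
Those in $S$ contribute $O(R^n\log R)$ by Proposition \ref{bad}(1) and (3).
\end{proof}

The reverse inequality also holds, and it survives the removal of a small proportion of the $\mu$.

\begin{prop}\label{spread}
There is $\kappa>0$ such that, for all large $R$ and every subset $\Omega$ of $F$ with at most $\kappa R^{2d}$ elements,
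$$\sum_{\mu\notin\Omega,\ \Tr\mu\leq R^2}h_{y_0}(Z(\mu))\geq\kappa R^n\log R.$$
\end{prop}

We use the following consequence of \cite[Theorems 1.1 and 1.2]{It20}. Regard $E_0$ as a subfield of $K$ through its action on $H^{2,0}$, enlarging $K$ if needed. Let $\mathfrak q$ be the place of the maximal totally real subfield of $E_0$ below $w$. For all but finitely many $w$ such that $\mathfrak q$ is inert in $E_0$, the reduction of $X_0$ has Picard number $22$, and its Artin invariant is the residue degree of $\mathfrak q$.

Let $p$ be a large prime whose Frobenius in the Galois closure of $E_0$ is complex conjugation, and choose $w$ above $p$. Such primes have positive density. The Artin invariant is then $1$, so the N\'eron--Severi lattice has determinant $-p^2$. Hence $L=L_w$ is an integral lattice of rank $n$, and
\begin{equation}\label{det}
[L^\vee:L]=c_pp^2\quad\text{with } c_p\mid\det N.
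\end{equation}

\begin{lem}\label{pairs}
There is $\nu>0$ such that, for $p\leq R^\nu$ as above, the number of pairs $v,v'\in L$ of length at most $R$ with $q(v)=q(v')$ is $O(R^{2n-2d}/p^2)$.
\end{lem}

\begin{proof}
Put $a=v-v'$ and $b=v+v'$. We count the pairs $a,b\in L$ of length at most $2R$ with $\langle a,b\rangle=0$. Those with $a=0$ contribute $O(R^n)$.

For an $F$-line $\mathfrak l$ in $L\otimes\Q$, let $H$ and $H^*$ be the covolumes of $L\cap\mathfrak l$ and $L^\vee\cap\mathfrak l$. These lattices are stable under $\mathcal O$. So all their successive minima are of the order of $H^{1/d}$ and $(H^*)^{1/d}$ respectively. Thus only lines with $H\ll R^d$ contain a nonzero $a$, and each contains $O(R^d/H)$ of them. We consider only these lines.

The vector $b$ lies in $L\cap\mathfrak l^\perp$, of rank $n-d$. The dual of this lattice is the orthogonal projection of $L^\vee$ to $\mathfrak l^\perp$. By \eqref{det}, $L\cap\mathfrak l^\perp$ has covolume of the order of $pH^*$. Call $\mathfrak l$ \emph{degenerate} if the dual has a nonzero vector of length at most $1/R$.

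If $\mathfrak l$ is not degenerate, the successive minima of $L\cap\mathfrak l^\perp$ are $O(R)$ by transference. There are then $O(R^{n-d}/pH^*)$ vectors $b$. So these lines contribute
\begin{equation}\label{lines}
\ll\frac{R^n}{p}\sum_{\mathfrak l}\frac1{HH^*}.
\end{equation}
The successive minima of $L$ lie between $1$ and $O(p)$, and those of $L^\vee$ are $O(1)$. Counting lines through their shortest vectors, we find $O(s^r/p+p^n)$ lines with $H\leq s$, and $O(ps^r+p)$ lines with $H^*\leq s$. Also $H\geq1$, and $H/H^*$ is an integer dividing $c_pp^2$. So either $H/H^*\leq|\det N|$ or $H/H^*\geq p$. Summing over dyadic ranges, the two kinds of lines contribute to the sum in \eqref{lines} respectively
$$\ll\sum_{H\ll R^d}\frac1{H^2}\ll\frac{R^{n-2d}}p+p^{O(1)},\qquad
\ll\frac1p\sum_{H^*\ll R^d/p}\frac1{(H^*)^2}\ll\frac{R^{n-2d}}{p^{r-2}}+p^{O(1)}.$$
For $\nu$ small, \eqref{lines} is therefore $O(R^{2n-2d}/p^2)$.

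If $\mathfrak l$ is degenerate, choose $\xi\in L^\vee\setminus\mathfrak l$ whose projection has length at most $1/R$, and put $\Pi=\mathfrak l+F\xi$. The covolume of $L^\vee\cap\Pi$ is $O(H^*R^{-d})=O(1)$. Nonzero vectors of $L^\vee$ have length $\gg p^{-2}$. So $\Pi$ is spanned by vectors of $L^\vee$ of length $p^{O(1)}$, and there are $p^{O(1)}$ such planes. Each contains $O(R^{2d})$ vectors $a$, and each nonzero $a$ allows $O(R^{n-d})$ vectors $b$. The total is $p^{O(1)}R^{n+d}$. Since $n\geq4d$, this is $O(R^{2n-2d}/p^2)$ for $\nu$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spread}]
Let $p\leq R^\nu$ be as above, with $\nu\leq 1$. By \eqref{det}, $L$ has $\gg R^n/p$ nonzero vectors of length at most $R$. By Lemma \ref{pairs} and Cauchy--Schwarz, only $O(\kappa^{1/2}R^n/p)$ of them have $q(v)\in\Omega$. For $\kappa$ small, $\gg R^n/p$ vectors remain, each of depth at least $\log p$. By Proposition \ref{good}(1), the sum in the statement is $\gg R^n\sum_p(\log p)/p\gg R^n\log R$.
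\end{proof}

\section{Counting exceptional places}

We now prove Theorem \ref{lower}, and take $y=y_1$. It is enough to count places of $K$. A place $w\notin S$ is exceptional exactly when $L_w\neq0$.

\begin{lem}\label{density}
The set of primes below an exceptional place of $K$ has either positive lower density or density zero.
\end{lem}

\begin{proof}
Induce $T\otimes\Q_3(1)$ from $K$ to $\Q$, and let $\G$ be the image of Galois. By the Tate conjecture, a large prime lies below an exceptional place exactly when its Frobenius in $\G$ has an eigenvalue that is a root of unity. The characteristic polynomials are rational. So this means that $\det(g^m-1)$ vanishes on the Frobenius, for a fixed $m$. The zero set of this analytic function on $\G$ has either nonempty interior or measure zero. Chebotarev's theorem concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
In the first case of Lemma \ref{density}, $J(B)$ grows at least like a power of $B$. Assume that we are in the second case.

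By \eqref{compare}, Lemma \ref{degree} and Proposition \ref{upper}, we have $h_{y_1}(Z[R])\ll R^n\log R$. Propositions \ref{good}(1) and \ref{bad}(2) turn this into
\begin{equation}\label{total}
\sum_wn_w\sum_{v\in L_w,\ 0<\|v\|\leq R}\delta_w^+(v)\ll R^n\log R.
\end{equation}
Let $\mathcal P$ be the set of places $w\notin S$ such that $L_w$ has a nonzero vector of length at most $R$. We claim that
\begin{equation}\label{claim}
\#\mathcal P\gg R^{2d}.
\end{equation}
To prove this we may assume that $\#\mathcal P\leq R^{2d}$. Then
\begin{equation}\label{sparse}
\sum_{w\in\mathcal P}\frac{\log p}p=o(\log R).
\end{equation}
Indeed, the primes $p\leq R^{3d}$ contribute $o(\log R)$ because they lie in a set of density zero, and the others contribute $o(1)$.

\bigskip

Put $c_w=s_w=0$ if $w$ is finite, and $c_w=\log2$, $s_w=-\log R$ if $w$ is archimedean. Then $\delta_w(v)\geq s_w$ for $0<\|v\|\leq R$, and for distinct nonzero $v,v'$,
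\begin{equation}\label{ultra}
\delta_w(v-v')\geq\min(\delta_w(v),\delta_w(v'))-c_w.
\end{equation}
Fix a small $\varepsilon>0$ and let $R$ be large. The implied constants in the next two steps do not depend on $\varepsilon$.

Let $v\in L_w$ with $0<\|v\|\leq R$. Call $v$ \emph{old} if $\delta_w(v)\leq\delta_w(u)+c_w$ for some $u\in L_w$ with $0<\|u\|\leq\varepsilon R$, and \emph{new} otherwise. By \eqref{ultra}, two distinct new vectors are more than $\varepsilon R$ apart. So each place has $O(\varepsilon^{-n})$ new vectors.

\bigskip

We show that old vectors carry little height. Let $A_w(R,s)$ be the set of $v\in L_w$ with $0<\|v\|\leq R$ and $\delta_w(v)\geq s$. Then
$$\sum_{v\text{ old}}(\delta_w(v)-s_w)\leq\int\#A_w(R,s)\,ds,$$
where the integral is over those $s\geq s_w$ for which $A_w(\varepsilon R,s-c_w)$ is nonempty. We split this range in two.

Suppose first that $A_w(R,s)$ contains $n$ independent vectors.
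\begin{itemize}
\item If $w\notin S$, Proposition \ref{good}(2) gives $\#A_w(R,s)\ll R^n/p^j$ for $(j-1)\log p<s\leq j\log p$. The integral is $O(R^n(\log p)/p)$.
\item If $w\in S$ is finite, the subgroup where $\delta_w\geq s$ has index $\gg e^s$, since a fixed nonzero vector has order $\gg e^s$ in the quotient. The integral is $O(R^n)$.
\item If $w$ is archimedean, the conditions on $v$ define a symmetric convex body of volume $O(R^{n-1}e^{-s})$. The integral is again $O(R^n)$.
\end{itemize}
By \eqref{sparse}, the sum of these contributions over all places is $o(R^n\log R)$.

For the other values of $s$, the set $A_w(R,s)$ lies in a subspace of dimension less than $n$. It is covered by $O(\varepsilon^{1-n})$ sets of diameter $\varepsilon R$. By \eqref{ultra}, each of them contains at most $1+\#A_w(\varepsilon R,s-c_w)$ of its points. Since $A_w(\varepsilon R,s-c_w)$ is nonempty,
$$\#A_w(R,s)\ll\varepsilon^{1-n}\,\#A_w(\varepsilon R,s-c_w).$$
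Integrate over $s$, sum over $w$, and apply \eqref{total} with $\varepsilon R$ in place of $R$. The shift $c_w-s_w$ at the archimedean places adds $O((\varepsilon R)^n\log R)$ to that bound. The result is $O(\varepsilon^{1-n}(\varepsilon R)^n\log R)$. Altogether,
\begin{equation}\label{old}
\sum_wn_w\sum_{v\text{ old}}(\delta_w(v)-s_w)\ll(\varepsilon+o(1))\,R^n\log R.
\end{equation}

\bigskip

Let $\Omega$ be the set of values $q(v)$ of the new vectors at all places. It has $O(\varepsilon^{-n}(\#\mathcal P+\#S))$ elements. Let $Z$ be the sum of the $Z(\mu)$ with $\mu\notin\Omega$ and $\Tr\mu\leq(R/2)^2$. By Propositions \ref{good}(1) and \ref{bad}(1), $h_{y_1}(Z)$ is at most the left-hand side of \eqref{old}. By \eqref{compare} and Lemma \ref{degree},
$$h_{y_0}(Z)\ll(\varepsilon+o(1))\,R^n\log R.$$
For a small fixed $\varepsilon$, this contradicts Proposition \ref{spread} unless $\#\Omega>\kappa(R/2)^{2d}$. This proves \eqref{claim}.

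Each $w\in\mathcal P$ is exceptional, and contributes to \eqref{total} at least $n_w\log p$, which is the logarithm of its norm. By \eqref{claim}, this logarithm is $O(R^{n-2d}\log R)$ for at least half of the places in $\mathcal P$. Given $B$, choose $R^{n-2d}$ to be a small multiple of $\log B/\log\log B$. Then
$$J(B)\gg R^{2d}\gg\Big(\frac{\log B}{\log\log B}\Big)^{\frac{2d}{n-2d}},$$
and $2d/(n-2d)=2/(r-2)$.
\end{proof}

\end{document}
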